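# Polynomials with one $\mathbb C^2$-fiber are variables

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $f$ be a polynomial in three complex variables such that the surface $f=0$ is isomorphic to $\mathbb C^2$. We prove that $f$ is linear in a suitable polynomial coordinate system. Equivalently, every closed algebraic embedding of $\mathbb C^2$ in $\mathbb C^3$ is rectifiable. This is the Abhyankar–Sathaye conjecture in dimension three, the only dimension in which it remained open.

## 1. Introduction

A polynomial on $\mathbb C^n$ is called a *variable* if it is a component of a polynomial automorphism. Abhyankar, Moh and Suzuki proved that an irreducible polynomial on $\mathbb C^2$ whose zero fiber is a line is a variable [AbMo], [Su]. Abhyankar and Sathaye [Sa] conjectured the same in all dimensions:

*If $\mathbb C[x_1,\dots,x_n]/(f)$ is a polynomial ring in $n-1$ variables, then $f$ is a variable.*

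Counterexamples for all $n\ge4$ were found recently [OA1], [OA2]. For $n=3$ the conjecture was known for equations of special shape [Sa], [Wr], [RuSa], for surfaces of small degree [BvS], [Ku], and for semi-invariants of a $\mathbb C^*$-action [KoRu], [KKMR]. The main general result is due to Kaliman [Ka] and uses [KaZa]: a polynomial on $\mathbb C^3$ whose *general* fibers are planes is a variable. What was missing is a passage from one fiber to the general one, and we supply it here.

**Main Theorem.** *Let $f\in\mathbb C[x,y,z]$, and suppose that $\mathbb C[x,y,z]/(f)$ is a polynomial ring in two variables. Then $f$ is a variable.*

Put $K=\mathbb C(f)$, and let $F$ be a general fiber and $X_K$ the generic fiber of $f$. A *cylinder* in $X_K$ is a nonempty open subset of the form $C\times_K\mathbb A^1_K$. Put $\Omega=dx\wedge dy\wedge dz$ and $\omega=\Omega/df$. The proof has three steps, in each of which $f$ is as in the Main Theorem.

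**Lemma I.** *The logarithmic Kodaira dimension $\bar\kappa(F)$ is at most $0$. If it equals $0$, then $\omega|_F$ is a logarithmic form.*

Make $f$ monic in $z$. A divisor at infinity of $\mathbb C^3$ can then be viewed as a non-archimedean disc in the $z$-line. Enlarging the disc until it contains a root of $f$, we connect the divisor with a divisor at infinity of the plane $f=0$. If $F$ is of general type, then weak positivity and a Hodge-theoretic argument yield a divisor on which suitable extensions of *all* functions on the plane are bounded. This is impossible.

The obstacle is that pluricanonical forms might vanish along a part of the boundary of the plane. We remove it in Section 3, which is the core of the paper. That section combines the vanishing of the third homology of Runge domains [AnNa] with the approximate roots of [AbMo] and the valuative tree of [FaJo].

**Lemma II.** *If the conclusion of Lemma I holds, then $X_K$ contains a cylinder.*

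A cylinder in $F$ need not descend to $K$ (see [DuKi]). The function $y$ on the Russell cubic $x+x^2y+z^2+t^3=0$ has a plane as its zero fiber and shows that Lemma II fails for other contractible threefolds. We show that, in the absence of a cylinder, $F$ is the Milnor fiber of a simple or simple elliptic singularity. We exclude these surfaces by means of leading parts of locally nilpotent derivations, a method due to Makar-Limanov [M-L] and Derksen [De].

**Lemma III.** *If $X_K$ contains a cylinder, then $f$ is a variable.*

This is a short consequence of Kaliman's theorem. The three lemmas together give the Main Theorem.

The use of the Kodaira dimension follows the proof of the Abhyankar–Moh–Suzuki theorem in [GuMi], and Proposition 2.1 extends the Euler characteristic argument of [Su]. The linearization theorem for $\mathbb C^*$-actions is not used.

## 2. Preliminaries

**Convention 2.1.** Throughout, $X=\mathbb C^3$, $A=\mathbb C[x,y,z]$, $F_c=f^{-1}(c)$, $F_0\simeq\mathbb C^2$ and $U=X\setminus F_0$. We denote by $\partial F$ the link of $F$ at infinity and by $T$ the monodromy around $0$. Linear coordinates are chosen so that $f$ is monic in $z$ of degree $n=\deg f$.

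### 2.1. Homology of the fibers

**Proposition 2.1.** *(1) For $c\ne0$ the specialization map $H^*_c(F_c,\mathbb Z)\to H^*_c(F,\mathbb Z)$ is an isomorphism. In particular, $F_c$ is reduced and irreducible, and the homological monodromy around $c$ is trivial.*

*(2) With coefficients in $\mathbb Z$ or $\mathbb Z/p$, the operator $1-T$ is invertible on $H^i(F)$ for $i>0$, on $H^1(\partial F)$ and on $H_1(\partial F)$.*

*(3) For all but finitely many $t\in\mathbb Q/\mathbb Z$, the local system on $U$ defined by $f^t$ has no cohomology.*

**Proof.** Let $k$ be a field and let $\mathcal C$ be the cone of the trace map $Rf_!k\to k[-4]$. Since $X$ and $F_0$ are smooth and acyclic, $R\Gamma_c(\mathbb C,\mathcal C)=0$ and $\mathcal C_0=0$. A perverse sheaf on $\mathbb C$ has its stalks, and also its compactly supported cohomology, in two consecutive degrees. Hence every perverse cohomology sheaf $P$ of $\mathcal C$ has the same two vanishing properties, and $R\Gamma_c(\mathbb C^*,P)=0$.

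The Euler characteristic of $P$ on $\mathbb C^*$ is the sum of the dimensions of its vanishing cycles at the points $c\neq0$. Thus $P|_{\mathbb C^*}$ is a shifted local system, and $1-T$ is invertible on it. As $k$ is arbitrary, all the assertions follow by Poincaré duality and the exact sequence of $(F,\partial F)$. Note that $f-c$ is not a proper power, since $f$ is irreducible. $\square$

### 2.2. The proof of Lemma III

The ring of $X_K$ is factorial. Therefore a cylinder gives a nonzero locally nilpotent derivation of $A$ which kills $f$. Its kernel is a polynomial ring $\mathbb C[p,q]$ [Mi1], and the map $(p,q):X\to\mathbb C^2$ is surjective [Bo]. The curve $f=0$ in $\mathbb C^2$ is smooth because $F_0$ is, and it is dominated by $\mathbb C^2$. So it is a line, and by [AbMo], [Su] we may assume $f=p$.

Now $q:F\to\mathbb C$ is an $\mathbb A^1$-fibration. Its fibers are reduced, since primes of $\mathbb C[p,q]$ remain prime in $A$. The group $H^2(F,\mathbb Z)$ is generated by the components of the reducible fibers, with one relation for each fiber.

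Suppose that a fiber has $k\ge2$ components. Send the components of all fibers in its $T$-orbit to $1\in\mathbb Z/k$, and the other generators to $0$. We get a nonzero $T$-invariant homomorphism, contrary to Proposition 2.1. Hence $F\simeq\mathbb C^2$, and $f$ is a variable by [Ka]. $\square$

### 2.3. Degree functions and discs

A *degree function* $v$ is the negative of a quasi-monomial valuation. It lies *at infinity* of an affine variety if some regular function has positive degree. We write $\hat P$ for the leading form of $P$ in the graded ring $\mathrm{gr}_v$.

If $v=-\mathrm{ord}_D$ is a divisorial degree function on $X$, we put
$$a(v)=1+\mathrm{ord}_D\,\Omega,\qquad a_t(v)=a(v)+t\,v(f).$$
These log discrepancies extend to all degree functions by homogeneity and linearity. Thus the form $g\,\Omega^m/f^{mt}$ is logarithmic at $v$ if and only if $v(g)\le m\,a_t(v)$. We call $v$ *horizontal* if it is trivial on $K$.

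Let $\beta$ be a degree function on $\mathbb C(x,y)$, extended to the algebraic closure. The *disc* with center $\zeta$ and radius $\rho\in\mathbb R$ is the set $\{z:\beta(z-\zeta)\le\rho\}$. We identify it with the degree function
$$v(P)=\max_k\big(\beta(\partial_z^kP(\zeta))+k\rho\big).$$
Every divisorial degree function which is nontrivial on $\mathbb C(x,y)$ is a disc. Moreover, $a(v)$ equals the log discrepancy of $dx\wedge dy$ at $\beta$, minus $\rho$.

**Definition 2.1.** The *level* of a disc $v$ is $v(f)$. The disc is *rooted* if $\beta$ lies at infinity and the disc contains a root $z_i$ of $f$. In that case $\delta(P)=\beta(P(x,y,z_i))$ is a degree function at infinity of $F_0$, which we call a *sheet* of $v$.

**Remark 2.1.** (1) If $\delta$ is a sheet of $v$, then $v(P)\ge\delta(P|_{F_0})$ for all $P\in A$.

(2) Suppose that $\beta$ lies at infinity and the disc contains no root. Enlarge it until it first contains one. This preserves the level and strictly decreases $a_t$.

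(3) If $v$ lies at infinity and $v(f)\le0$, then $\beta$ lies at infinity, because $f$ is monic.

(4) The leading part $\hat\partial$ of $\partial_z$ is a nonzero locally nilpotent derivation of $\mathrm{gr}_vA$. The disc contains a root of $f$ if and only if $\hat\partial\hat f\ne0$.

## 3. Small discs

### 3.1. The tree at infinity

Fix coordinates on $F_0$. For a degree function $\delta$ at infinity of $F_0$, let $h(\delta)>0$ be the degree of a general linear form $\ell$ in these coordinates. Let $b(\delta)$ be the log discrepancy of $\omega|_{F_0}$.

Up to scaling these degree functions form a tree. We take the usual degree as its *origin*. The function $b/h$ has positive slope in every *outward* direction, that is, every direction leading away from the origin [FaJo, Appendix A].

Let $v$ be a disc of level $\sigma$ centered at a root $z_i$, and let $\delta$ be the corresponding sheet. Let $N(\tau)$ be the number of roots in the disc of level $\tau$ about $z_i$. We have $v(f)=\sum_j\max(\rho,\beta(z_i-z_j))$ and $\omega=dx\wedge dy/f_z$. Hence
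$$a_t(v)=b(\delta)+\int_{-\infty}^{\sigma}\Big(1-\frac1{N(\tau)}\Big)d\tau-(1-t)\sigma. \tag{3.1}$$

Let $Y$ be the normalization of $\mathbb C^2_{x,y}$ in the splitting field of $f$, and let $G$ be the Galois group. The roots $z_1,\dots,z_n$ are regular on $Y$ and define finite maps $\pi_i:Y\to F_0$. From now on $\beta$ is a degree function at infinity of $Y$. We denote its sheets by $\delta_i$ and put $h_i=h(\delta_i)$. The smallest disc containing $z_j$ and $z_k$ is denoted by $D_{jk}$.

Take a $G$-equivariant completion of $Y$ and a curve $C\subset Y$ whose closure forms, together with the boundary, a simple normal crossing divisor near infinity. The degree functions that are monomial for this divisor form a graph. Its vertices are the boundary curves $E$, and its edges correspond to crossing points. The edges given by $C$ are infinite; we call them *ends*.

Every point $q\in E$ gives a direction at $E$. If $q$ is not a crossing point, we regard this direction as an end along a transversal curve. We always refine the graph so that the following hold on each open edge:

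- the finitely many functions under discussion are monomial;
- the inequalities between their degrees do not change;
- each $\delta_i$ moves either outward or inward.

Let $\beta=-\mathrm{ord}_E$, and suppose that $\delta_i$ is not the origin. For $\varphi\in\mathbb C(Y)^*$ put
$$\mathrm{ord}_q\varphi=\frac1{h_i}\,\mathrm{ord}_q\Big(\big(\varphi^{h_i}/(\ell\circ\pi_i)^{\beta(\varphi)}\big)\big|_E\Big).$$
Then $\sum_q\mathrm{ord}_q\varphi=0$. The slope of $\beta(\varphi)/h_i$ in the direction $q$ is a negative multiple of $\mathrm{ord}_q\varphi$.

### 3.2. Runge domains

**Convention 3.1.** In this section $g\in A$ is nonconstant on $F_0$, and $M$ is a large integer. A rooted disc $v$ is *small* if $v(f)<0$ and $v(fg^M)<0$. Two indices $j,k$ belong to the same *cluster* at $\beta$ if $j=k$ or $D_{jk}$ is small. Since $g|_{F_0}$ has positive degree, we can choose $M$ so that an index whose sheet is the origin forms a cluster by itself.

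**Lemma 3.1.** *Let $\beta$ move along a segment on which $\delta_i$ moves outward. Suppose that $i$ and $j$ belong to one cluster at some interior point. Then $\delta_j$ also moves outward there, and $i,j$ remain in one cluster on the rest of the segment, including its endpoint.*

**Proof.** The open set
$$\mathcal R=\{\|(x,y)\|<2R,\ |f|<\varepsilon,\ |fg^M|<\varepsilon\}$$
is Stein and Runge in $\mathbb C^3$. By [AnNa], $H_3(\mathcal R,\mathbb Z)=0$ and $H_2(\mathcal R,\mathbb Z)$ is torsion free. Hence $H_3(\mathcal R,\mathbb Z/k)=0$ for every $k$. We shall intersect 3-cycles in $\mathcal R$ with finitely many locally finite 3-cycles. First $\varepsilon$ is taken small, and then $R$ large.

*The locally finite cycles.* Let $J$ be a cluster at a divisorial point $\beta'$, and let $l\in J$. Take a real arc $\gamma(s)$, $s\ge s_0$, which tends transversally to a general point of the corresponding divisor. Let $\rho$ be the supremum of the radii of the small discs about $z_l$, and consider the discs
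$$|z-z_l(\gamma(s))|\le\eta s^{\rho}.$$
For small $\eta$ and large $s_0$ they contain exactly the roots in $J$. On their boundary circles $\max(|f|,|fg^M|)$ is bounded below by a positive constant.

Let $\Gamma_J$ be the intersection of $\mathcal R$ with this family of discs. For small $\varepsilon$, its boundary in $\mathcal R$ consists of $|J|$ tiny neighborhoods of roots over $\gamma(s_0)$. Construct in the same way $\Gamma_0$ for an index whose sheet is the origin. Join the initial points of the roots in $J$ to the initial point of $\Gamma_0$ by paths in the connected surface $F_0\setminus\{f_z=0\}$. Adding the thin tubes along these paths to $\Gamma_J-|J|\Gamma_0$, we obtain a locally finite cycle $\Gamma$ in $\mathcal R$.

*The compact cycles.* Let $\beta$ be a general rational point of the segment, and let $I$ be the cluster of $i$ there. The manifold $F_0\cap\{\|(x,y)\|=R\}$ is a plumbing along the tree at infinity. For $k\in I$, the sheet $\delta_k$ defines a torus in it, which cuts off the outward part $B_k$. We use the same letter for the corresponding branch of the tree. All these tori can be taken to be images of one torus $\mathbb T\subset Y$ which is invariant under the stabilizer of $\beta$.

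Let $n_k$ be the number of indices in $I$ with sheet $\delta_k$. Over $\mathbb T$, the segments joining the roots $z_k$, $k\in I$, to their barycenter lie in $\mathcal R$. They deform $\partial B_k$ into $\epsilon_kn_k$ times the torus traced by the barycenter. The sign $\epsilon_k$ records whether $\delta_k$ moves outward. After adding these homotopies, $B_k$ becomes a cycle modulo $n_k$, and $\epsilon_kn_lB_k-\epsilon_ln_kB_l$ becomes an integral cycle.

The homotopies miss $\Gamma$. The intersection number of $B_k$ with $\Gamma$ is the number $m_k(J)$ of indices in $J$ whose sheet lies in $B_k$. Therefore
$$\epsilon_k\,m_k(J)/n_k\ \text{ is an integer independent of } k\in I. \tag{3.2}$$
Taking $J$ with $m_i(J)>0$, we see that all the signs agree.

Two branches $B_k,B_l$ are equal or disjoint. Indeed, suppose that $B_l\subsetneq B_k$. Apply (3.2) to the cluster $I$ at a point slightly before $\beta$. Then $m_k>0$, hence $m_l>0$, and so $B_{l'}\subsetneq B_l$ for some $l'\in I$. This cannot continue indefinitely.

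Finally, suppose that the cluster first breaks at $\beta'$. Take $\beta$ just before $\beta'$, and let $J\subsetneq I$ be the cluster of $i$ at $\beta'$. By the previous paragraph, $m_k(J)$ is the number of indices in $J$ which have sheet $\delta_k$ at $\beta$. Since $m_i(J)>0$, (3.2) gives $m_k(J)=n_k$ for all $k$. Thus $J=I$, a contradiction. $\square$

### 3.3. Monotonicity of levels

We need a standard property of approximate roots.

**Lemma 3.2.** *Let $p$ be a monic polynomial over a valued field of residue characteristic zero. Suppose that every maximal disc on which $\mathrm{ord}\,p\ge\lambda$ contains exactly $k$ roots of $p$. Let $r$ be the polynomial part of $p^{1/k}$. Then $\mathrm{ord}\,r\ge\lambda/k$ on these discs.*

**Proof.** We may assume that the field is complete and algebraically closed. Choose a center $c_j$ in each disc. Outside the discs, $p/\prod(w-c_j)^k$ differs from $1$ by a function of positive order. So $p^{1/k}$ is analytic there, and it is the sum of $r$ and of its principal parts around the discs. Outside a slightly enlarged disc, the corresponding principal part is bounded by the size of $p^{1/k}$ on the boundary of that disc. This bounds $r$ on the boundaries of the enlarged discs, and hence inside them. Now let the enlarged discs shrink. $\square$

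**Theorem 3.1.** *Let $e$ be an edge, oriented so that $\delta_i$ moves outward, and let $j,k$ belong to the cluster of $i$ on $e$. Then along $e$*

*(a) $h_j/h_i$ is constant;*

*(b) the level of $D_{jk}$, divided by $h_i$, does not increase;*

*(c) this quotient is constant, unless the stabilizer of $e$ and $D_{jk}$ in $G$ permutes transitively the maximal open subdiscs of $D_{jk}$ that contain roots.*

**Proof.** We use induction from the ends inward. Along an end given by a curve $C$ the $h_j$ are constant, and the degrees of regular functions do not increase. If the level of $D_{jk}$ decreases, then all roots in $D_{jk}$ coincide on $C$. Since $F_0$ is smooth, the inertia group of $C$ permutes them transitively.

Now let $E$ be the outer vertex of $e$, and let $I$ be the cluster of $i$ at $E$. By Lemma 3.1, $I$ contains the cluster on $e$, and each point of $E$ is inward either for all $j\in I$ or for none. The tree has just one inward direction at $\delta_j$. So the stabilizer $G_{E,j}$ of $E$ and $j$ permutes the inward points transitively.

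Compare the orders $\mathrm{ord}_q$ defined by means of $h_i$ and of $h_j$. They agree at the outward points, by (a). On a $G$-invariant function of nonzero degree, their difference is the same at all inward points, and the sum of the differences is zero. Hence the two orders coincide, which proves (a).

Let $D$ be a small disc at $E$ centered at $z_j$, $j\in I$, and let $G_D$ be the stabilizer of $E$ and $D$. Put $w=(z-z_j)/\tau$, where $\beta(\tau)$ is the radius of $D$. (If necessary, $\tau$ is a root of an element of $\mathbb C(Y)$.) Then
$$\hat f=\hat\chi\,p(w),\qquad p=\prod_\alpha p_\alpha^{n_\alpha}\in\mathbb C(E)[w].$$
Here $\chi$ does not depend on $z$, and each $p_\alpha$ is monic with simple roots forming one $G_D$-orbit. Put $o_q=-\mathrm{ord}_q\chi/\deg p$. For a monic polynomial $r$ and a $q$-adic disc or point $\Delta$ of the $w$-line, put
$$\nu_q(r,\Delta)=\min_\Delta\,\mathrm{ord}_q\,r-o_q\deg r.$$
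These numbers do not depend on the choice of $w$ and are compatible with the action of $G_D$. If $u\in\mathbb C(E)$ and $r(u)\ne0$, then
$$\sum_q\nu_q(r,u)=0. \tag{3.3}$$
A disc $\Delta$ describes a way to move $D$ in the direction $q$. Under this motion the slope of the normalized level is a negative multiple of $\nu_q(p,\Delta)$.

Let $q$ be outward. By (b), all roots of $p$ lie in one disc $\Delta_q$ with $\nu_q(p,\Delta_q)=0$. Roots of different factors $p_\alpha$ cannot lie in a smaller disc, since a minimal such disc would contradict (c). Thus
$$\nu_q(p_\alpha,u)=0\quad\text{if $u$ is a root of another factor.} \tag{3.4}$$
By (3.3) and the transitivity on inward points, (3.4) holds at the inward points too.

Let $q$ be inward. Its stabilizer in $G_D$ is transitive on the roots of each $p_\alpha$. Let $\Delta$ be the smallest disc containing two given distinct roots of $p$. Two maximal open subdiscs of $\Delta$ which contain roots of the same factor are conjugate.

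Suppose that the subdiscs containing roots are not all conjugate. Then for each $\alpha$ one of them contains no root of $p_\alpha$. By (3.4), $\nu_q(p_\alpha,\Delta)=0$ for all $\alpha$, and so $\nu_q(p,\Delta)=0$. This proves (c).

For (b), suppose that $\nu_q(p,\Delta)>0$. By what we have just shown, $\Delta$ contains roots of only one factor $p_\alpha$, say $k\ge2$ of them. By (3.4), $\nu_q(p_\alpha,\Delta)>0$. The conjugates of $\Delta$ contain all roots of $p_\alpha$. Let $r$ be the polynomial part of $p_\alpha^{1/k}$, and let $u$ be any root of $p_\alpha$. Lemma 3.2 gives $\nu_q(r,u)>0$ at every inward point, while $\nu_q(r,u)\ge0$ at every outward point. By (3.3), $r(u)=0$. This is impossible, since $\deg r<\deg p_\alpha$. $\square$

**Corollary 3.1.** *Let $v$ be a rooted disc which is small, or which satisfies $v(f)\le0$ and $v(g)<0$. Move a sheet of $v$ a short distance toward the origin, keeping $v(f)/h$ fixed. Then $a_t(v)/h$ strictly decreases, for every $t$.*

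**Proof.** During a short move, all rooted discs properly contained in $v$ are small. By Theorem 3.1 the integral in (3.1), divided by $h$, does not increase inward. The term $b/h$ strictly decreases. $\square$

Note that if $g\notin fA$ and $v(g)<0$ for some rooted disc $v$, then $g$ is automatically nonconstant on $F_0$.

### 3.4. A pencil of lines

The following consequence is needed only for Lemma II.

**Proposition 3.1.** *Let $v$ be a divisorial rooted disc with $v(f)<0$, and let $v(g)<0$ for some $g\notin fA$. Suppose that $\mathrm{gr}_vA[1/\hat f]$ is the ring of a smooth affine threefold on which $\hat\Omega$ is regular. Then the generic fiber of $\hat f$ on this threefold contains a cylinder.*

**Proof.** Let $\delta$ be a sheet of $v$, and put $\sigma_0=v(f)/h(\delta)$. For $\sigma\le\sigma_0$, consider the discs of level $\sigma h$ over $\delta$ and over all sheets lying outward from it. We call them $\sigma$-discs.

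*Step 1. If all $\sigma$-discs $v'$ are small, then $v'(P)/h$ does not increase outward, for every $P\in A$.*

This is clear on the ends. At a vertex we use the notation of Theorem 3.1. Let $u$ be the root at which the disc is centered, and let $p_\alpha(u)=0$. Write $\hat P=\hat\chi_1p_\alpha^kr$, where $r$ is monic and $r(u)\neq0$. The numbers
$$\mathrm{ord}_q\chi_1+k\,o_q\deg p_\alpha+\mathrm{ord}_q\,r(u)$$
have sum zero. They are nonnegative at the outward points, by induction, and they are equal at all inward points. So they are nonpositive at the inward points.

By (3.4), $\nu_q(p_\alpha,\Delta)=0$ for the inward disc $\Delta\ni u$ with $\nu_q(p,\Delta)=0$. Hence $\hat P$ has nonpositive order on $\Delta$, as required.

*Step 2. All $\sigma_0$-discs are small.*

All $\sigma$-discs are small for $\sigma\ll0$. Suppose that they are small for some $\sigma\le\sigma_0$. Then $g$ has negative degree on them, by Step 1. Raising $\sigma$ by $\eta$ raises the radius by at most $\eta h$, and so it raises the degree of $g$ by at most $\eta h\deg_zg$. Since $\sigma_0<0$, we reach $\sigma_0$ by steps of fixed size.

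*Step 3.* Let $v'$ be a divisorial $\sigma_0$-disc. The product of the $G_D$-conjugates of $\ell\circ\pi_i$ has a leading form $\lambda\in\mathrm{gr}_{v'}\mathbb C(X)$ of positive degree, all of whose orders $\mathrm{ord}_q$ vanish. Consider the map $(\hat f,\lambda)$ on a smooth projective model of the fraction field of $\mathrm{gr}_{v'}A$. Let $\Phi$ be a component of a general fiber. It carries the 1-form
$$\vartheta=\hat\Omega/(d\log\hat f\wedge d\log\lambda).$$

The zeros and poles of $\vartheta$, and the poles of leading forms of polynomials, lie on the divisors given by pairs $(q,\Delta)$ with $\nu_q(p,\Delta)=0$. On such a divisor $\vartheta$ has order $s-1$, where $s$ is the slope of $a/h$ in the corresponding direction. This slope is normalized so that the slopes of $v'(\varphi)/h$, $\varphi\in\mathbb C(X)^*$, form the group $\mathbb Z$. The normalization is constant along a monomial segment. Thus, after subdivision, the values of $s$ at the two vertices of an edge are opposite.

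We claim that $s=1$ in all outward directions. On an end, $s$ is the log discrepancy of $dx\wedge dy$ along a curve in $\mathbb C^2$, so $s=1$. At a vertex, induction shows that $\vartheta$ has neither zeros nor poles in the outward directions. In each inward direction $s<0$ by Corollary 3.1, so $\vartheta$ has a pole of order at least two there. The curve $\Phi$ has at least one inward point, since it dominates $E/G_D$. Hence $\Phi\simeq\mathbb P^1$, there is exactly one such point, and $s=-1$ at it. This proves the claim.

Now take $v'=v$. By Step 1, all elements of $\mathrm{gr}_vA$ are regular on $\Phi$ away from its inward point. So the threefold is birationally covered by a family of affine lines lying in fibers of $\hat f$. Since $\vartheta$ has no zeros, the map from the family is étale along its general member. Over an open subset of the parameter space it is therefore an open embedding. $\square$

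## 4. The Kodaira dimension of the general fiber

In this section we assume that $\bar\kappa(F)\ge0$. Fix a smooth completion $V$ of $X$ on which $f$ extends to a morphism to $\mathbb P^1$, and such that the boundary $D$ and the closure $\bar F_0$ have simple normal crossings.

### 4.1. A logarithmic form on the complement

**Proposition 4.1.** *Let $g\in A\setminus fA$. Suppose that $g\,\Omega^m/f^{mt}$ is logarithmic at every $v$ at infinity with $v(f)\le0$. Then $a_t(v)\ge0$ for all such $v$.*

**Proof.** Suppose that $a_t(v)<0$. By Remark 2.1 we may assume that $v$ is rooted. Then $v(g)\le m\,a_t(v)<0$, so Corollary 3.1 applies. As the sheet moves toward the origin, $a_t/h$ decreases. Hence $v(g)$ stays negative, and the corollary continues to apply. At the origin we get $\deg(g|_{F_0})\le v(g)<0$, which is absurd. $\square$

Since $\bar\kappa(F)\ge0$, such a form exists for $t\ll0$. Let $t_0$ be the largest $t$ for which $a_t(v)\ge0$ whenever $v$ lies at infinity and $v(f)\le0$. It is rational. Formula (3.1), applied to a very small disc over the origin, shows that $t_0<1$. Put $\theta=\Omega/f^{t_0}$.

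**Lemma 4.1.** *Let $P\in A$, and suppose that $P\omega^m$ is logarithmic on $X_K$. Then there is $\tilde P\in A$ with $\tilde P\equiv P \pmod f$ such that $v(\tilde P)\le m\,a_{t_0}(v)$ whenever $v(f)>0$.*

**Proof.** Let $V'$ be the normalization of the base change $s^N=f$ of $V$, where $N$ is sufficiently divisible. Its fibers over $0$ and $\infty$ are reduced. If $D'$ is its horizontal boundary, then $(V',D')$ is log canonical. By the weak positivity theorem [Fu, Theorem 1.1], the bundle $s_*\mathcal O(m(K_{V'/\mathbb P^1}+D'))$ on $\mathbb P^1$ is nef. Hence it has global sections which form a basis over $\mathbb C[s]$.

Using $ds/s$, we regard these sections as logarithmic pluricanonical forms $\varphi_i\theta^m$, where $\varphi_i\in A[s,s^{-1}]$. Thus $v(\varphi_i)\le m\,a_{t_0}(v)$ for every extension of $v$. No $\varphi_i$ has a pole along $F_0$. Otherwise the norm of $\varphi_i\theta^m$ would satisfy the hypothesis of Proposition 4.1 with $t>t_0$.

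Write $P=\sum r_i(s)\varphi_i$ with $r_i\in\mathbb C(s)$. In the Laurent series of each $r_i$ at $s=0$, keep only the terms of nonpositive degree. The resulting function is regular along $F_0$, agrees with $P$ there, and satisfies the required bound. Its average over the Galois group is $\tilde P$. $\square$

**Proposition 4.2.** *(1) The form $\theta$ is logarithmic on $U$; in particular, $\omega|_F$ is logarithmic.*

*(2) There is a rooted disc $v_\infty$ with $v_\infty(f)>0$ and $a_{t_0}(v_\infty)=0$.*

*(3) Let $v$ be a divisorial degree function at infinity with $v(f)\le0$ and $a_{t_0}(v)=0$. Then $v(g)\ge0$ for all $g\in A\setminus fA$.*

**Proof.** By the definition of $t_0$, the form $\omega$ is logarithmic on $X_K$. Apply Lemma 4.1 to $P=1$. By Remark 2.1 we get $a_{t_0}(v)\ge0$ for every disc with $\beta$ at infinity, and equality is possible only for rooted discs. For the total degree this gives $nt_0\ge3$. If $v$ lies at infinity and $v(x),v(y)\le0$, then $a_{t_0}(v)\ge(nt_0-1)v(z)>0$. This proves (1).

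If (2) fails, then $\Omega/f^t$ is logarithmic for all rational $t$ slightly smaller than $t_0$. A nonzero logarithmic form on a cyclic cover of $U$ has a nonzero cohomology class [Del]. This contradicts Proposition 2.1(3).

In (3) the disc $v$ is rooted. If $v(g)<0$, then Corollary 3.1 gives a nearby disc with $a_{t_0}<0$, contrary to (1). $\square$

### 4.2. The proof of Lemma I

It remains to exclude the case $\bar\kappa(F)\ge1$. Let $D_K$ be the boundary of the generic fiber $V_K$. The divisor of $\omega$, viewed as a logarithmic form, is the effective divisor $\sum a(D_i)D_i$ supported on $D_K$.

Suppose that all its coefficients are positive. Then $x\omega^m$ and $y\omega^m$ are logarithmic for large $m$. By Lemma 4.1, $x$ and $y$ have nonpositive degree on a sheet of $v_\infty$. This is impossible, since the sheet lies at infinity.

So $a(W)=0$ for some component $W$ of $D_K$, irreducible over $K$. By Proposition 4.2(3), no nonzero regular function on $X_K$ vanishes along $W$. Therefore $D_K-W$ supports no big divisor. In particular, $\bar\kappa(F)\ne2$.

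Let $\bar\kappa(F)=1$, and let $V_K\to B$ be the Iitaka fibration. The divisor $\sum a(D_i)D_i$ contains a whole fiber. Hence the image $B^\circ$ of $X_K$ is affine, and a general fiber of $X_K\to B^\circ$ is geometrically $\mathbb C^*$. A whole fiber together with a curve dominating $B$ supports a big divisor. So $W$ is the entire part of $D_K$ that dominates $B$, and it is the only pole of $\omega$. The residue of $\omega$ is then a nonzero holomorphic 1-form on $W$.

*Case 1: $W$ is geometrically connected.* Take small loops around the punctures of $B^\circ$. The circles in the fibers $\mathbb C^*$ over these loops form a union of tori and Klein bottles in $\partial F$. Its class in $H^1(\partial F,\mathbb Z/2)$ is $T$-invariant. The class is nonzero: the surface is crossed once by a loop which runs along a fiber and returns along $W$. This contradicts Proposition 2.1(2).

*Case 2: $W$ consists of two conjugate sections.* Then $B$ has positive genus. The group $H^1(B^\circ,\mathbb Q)$ embeds in $H^1(F,\mathbb Q)$, so $\det(1-T)=\pm1$ on all its subquotients. The reduced permutation module of a set with at least two elements does not have this property. Hence $B^\circ$ has a single puncture.

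The Hodge structures $H^1(B)$ form a polarized variation over $\mathbb C^*$, which is isotrivial. So, over some field $\mathbb C(s)$ with $s^N=f$, the punctured curve becomes a constant curve $B_0\setminus\{\infty\}$, and $T$ acts by an automorphism $\tau$ of $B_0$. Since $1-\tau$ is an automorphism of the Jacobian, $\infty$ is the only fixed point of $\tau$. It follows that every $\mathbb C((f))$-point of $B$ reduces to $\infty$.

Let $\xi$ be a nonconstant $\tau$-invariant regular function on $B_0\setminus\{\infty\}$. It is regular on $X_K$. It has a pole along $F_0$, because a formal section of $f$ passes through every point of $F_0$. Thus
$$g=r(f)f^k\xi\in A\setminus fA$$
for some $k>0$ and some polynomial $r$ with $r(0)\ne0$.

By Remark 2.1(2), $a>0$ on the components of $D$ that lie over points of $\mathbb C^*$. So the residue of $\theta$ along $W$ is a nonzero logarithmic 2-form on $B_0\times\mathbb C^*$, and it has a pole along $B_0\times\{0\}$. On a sufficiently high model this pole is cut out by a boundary divisor $v$ with
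$$v(f)<0,\qquad v(\xi)=0,\qquad a_{t_0}(v)=0.$$
Then $v(g)<0$, contrary to Proposition 4.2(3). $\square$

## 5. The existence of a cylinder

**Convention 5.1.** In this section the conclusion of Lemma I holds, and we assume that $X_K$ contains no cylinder. We shall obtain a contradiction.

### 5.1. The generic fiber

**Proposition 5.1.** *We have $X_K=S\setminus W$, where $S$ is a normal projective surface and $W$ is a geometrically irreducible ample curve. Let $d$ be the order of the pole along $W$. The graded ring of $d$ defines a cone which is, geometrically, one of the following:*

*(E) a simple singularity $E_6$, $E_7$, $E_8$, or a simple elliptic singularity $\tilde E_8$;*

*(AD) the cone $\zeta^m=Q(u_1,u_2)$, where $Q$ is a binary form of degree $r$ with distinct roots, $d(u_i)=m$ and $d(\zeta)=r$. Here either $r=2$ and $m\ge3$ is odd, or $(r,m)=(3,2)$.*

*In case (AD) the divisor $\Gamma=\{\zeta=0\}$ on $W$ is a single closed point with residue field $\mathbb C(f^{1/r})$.*

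Thus $X_K$ is given by the equation of the cone plus terms of lower degree, and $F$ is the Milnor fiber of the cone.

**Proof.** Run the minimal model program for $(V_K,D_K)$ over $K$.

Let $\bar\kappa(F)=0$. Only curves in the divisor of the logarithmic form $\omega$ are contracted. We get a smooth surface with a connected anticanonical boundary whose complement is $X_K$. The boundary is not a cycle of rational curves, since then $H_1(\partial F)$ would have a quotient $\mathbb Z$ with $T=\pm1$. So the boundary is a smooth elliptic curve on a del Pezzo surface. The meridian of this curve is a $T$-invariant element of $H_1(\partial F)$ whose order is the degree of the surface. Hence the degree is $1$, which is the case $\tilde E_8$.

Let $\bar\kappa(F)=-\infty$. A Mori fibration over a curve would give a cylinder. So we reach a surface $S$ of Picard rank one with $-(K_S+D_S)$ ample. By adjunction, $D_S$ has at most two geometric components.

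Suppose that there are two; they meet in one point. If they are numerically proportional, a weighted blow-up of this point turns them into fibers of a ruling, and we get a cylinder. Otherwise they are conjugate and have self-intersection less than $1$. In that case we blow up their common point and contract both of them.

We may therefore assume that $D_S=W$ is geometrically irreducible, that $(S,W)$ is purely log terminal, and that $(K_S+W)\cdot W<0$. The components of $D_K$ form a basis of $\mathrm{Pic}\,V_K$. Counting ranks, we see that no curve meeting $X_K$ was contracted, so $S\setminus W=X_K$.

By the Kawamata–Viehweg theorem, the graded ring of $d$ is the normal section ring of $W|_W$. It is log terminal, and it is Gorenstein because $K_S$ is a multiple of $W$. It is not regular, since $X_K$ is not a plane. Hence the cone is a simple singularity.

By Proposition 2.1, $1-T$ is invertible on the class group $H^2(\partial F,\mathbb Z)$ of the cone. For $A_{m-1}$ this means that $m$ is odd and that $T$ interchanges the two axes, so that they have equal weights. For $D_k$ it means that $k=4$ and that $T$ permutes the three special rays cyclically. The monodromy around the points $c\ne0$ is trivial, which gives the assertion on $\Gamma$. $\square$

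**Definition 5.1.** A fiber $F_c$ is *regular* if it is smooth and $\mathrm{gr}_dA/(f-c)$ is a cone of the same type as the generic one.

We use the classical description of these deformations by periods [Lo1], [Lo2].

- In the simple case, a deformation of lower degree is determined up to isomorphism by the periods of $\omega$, taken up to a common factor. It is smooth if and only if no root has period zero.
- In the case $\tilde E_8$, it is determined by the elliptic curve $W$ and a point of $\mathrm{Hom}(E_8,\mathrm{Pic}^0W)$.

In both cases, a deformation with the Euler characteristic of the Milnor fiber is smooth.

### 5.2. Regular fibers

**Proposition 5.2.** *The fibers $F_c$, $c\neq0$, cannot all be regular.*

**Proof.** Suppose that they are. In the simple case, the periods of the roots are algebraic functions of $f$ with neither zeros nor poles over $\mathbb C^*$. So they are monomials in $f$. Their exponents are equal, because the root system is irreducible. In the elliptic case, both the curve and the period point are constant on a finite cover of $\mathbb C^*$. Thus all the completed fibers over $\mathbb C^*$ are isomorphic.

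Their automorphism group is finite, except in type $A$. In that type its identity component is a torus $\mathbb C^*$ which $T$ inverts. The family is therefore trivial over a cyclic cover $s^N=f$. In type $A$ the deck transformation may involve a factor $s^k$ from the torus; after doubling $N$, conjugation by its square root removes it. We obtain
$$U\simeq(F\times\mathbb C^*)/\mu_N.$$
So $\mathbb C[U]$ is graded, and $f$ is homogeneous of positive weight. Let $v_+$ be the highest weight of a function and $v_-$ the negative of its lowest weight. For both degree functions, $\mathrm{gr}\,A[1/\hat f]=\mathbb C[U]$. By Convention 5.1, no nonzero locally nilpotent derivation of either graded ring kills $\hat f$.

The function $v_-$ lies at infinity. Otherwise the $\mathbb C^*$-action would keep cycles generating $H_2(F_c)$ in a bounded part of $X$ as $c\to0$. Such cycles are homologous to zero, because $F_0$ is smooth and acyclic. By Remark 2.1(4), $v_-$ is therefore a rooted disc.

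Suppose that a homogeneous function of nonnegative weight has a pole along $F_0$. Multiplying it by a power of $f$, we get $g\in A\setminus fA$ with $v_-(g)<0$. Proposition 3.1 then gives a cylinder. Hence every homogeneous function of nonnegative weight lies in $A$. If $\varphi$ has positive weight, then some $\varphi^k/f^l$ with $k,l>0$ has weight zero. So $\varphi\in fA$.

One of the coordinates, say $x$, satisfies $v_+(x)>0$. Then $\hat f$ divides $\hat x$ in $\mathrm{gr}_{v_+}A$. The leading part of $\partial_y$ is a nonzero locally nilpotent derivation which kills $\hat x$. Its kernel is factorially closed, so it kills $\hat f$. This is a contradiction. $\square$

**Proposition 5.3.** *In case (E) all fibers $F_c$, $c\ne0$, are regular.*

**Proof.** Work over a finite extension of $\mathbb C[[f-c]]$. Write the equation of the generic fiber in the versal normal form. Its leading part has good reduction; for $\tilde E_8$ this follows from the triviality of the monodromy.

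Rescale the three coordinates according to their weights, so that they and all deformation parameters are regular along $F_c$ but do not all vanish on it. We obtain a morphism from $F_c$ to the reduced surface $S_0$, which has isolated singularities. There are three possibilities.

*The image is a point.* By the choice of scale, the Milnor number of $S_0$ at this point is less than $b_2(F)$. The map $H^2_c(F_c)\to H^2_c(F)$ factors through the local Milnor fiber. This contradicts Proposition 2.1(1).

*The image is a curve.* Choose a coordinate $u$ which is nonconstant on it, and localize at the generic point of the reduction of the $u$-line. Our two models become smooth affine curves over a discrete valuation ring. The first is obtained from the second by a sequence of Néron blow-ups at closed points. The last of these has an affine line as its special fiber. So $F_c$ is generically fibered by affine lines over an affine curve.

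Complete a resolution of $F_c$ to a ruled surface with a section and a whole fiber in the boundary. The orthogonal complement of these two curves is the lattice $\mathbb Z^k$ with the form $-\sum x_i^2$. By Proposition 2.1(1), the lattice $H^2_c(F)$ maps to it, preserving the intersection form. But $H^2_c(F)$ contains $E_6$, which does not embed in a diagonal unimodular lattice.

*The morphism is dominant.* Then the two normal affine models have the same divisors, so they coincide. Thus $F_c=S_0$, and this surface is smooth because it has the same Euler characteristic as $F$. $\square$

Propositions 5.2 and 5.3 exclude case (E).

### 5.3. The graded ring in case (AD)

The generic cone has no nonzero homogeneous locally nilpotent derivation over $K$. Indeed, such a derivation would lift to the universal cover $\mathbb A^2$ of the cone and would kill a unique linear form, up to a factor. This form would be an eigenvector of the covering group, and its line would be Galois invariant. There is no such form.

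By Remark 2.1(4), the disc $d$ contains a root of $f$. From now on $V$ denotes a smooth completion of $X$ over the $f$-line with simple normal crossing boundary $D$. We choose it so that $V_K$ dominates $S$, and so that $V$ maps to a completion of $\mathbb C^2_{x,y}$ in which $d$ is centered on a curve. We also write $W$ for the component of $D$ given by $d$. The $z$-discs define a *ruling* of $W$ by affine lines, on which $f$ is a nonconstant polynomial.

**Proposition 5.4.** *The ring $R=\mathrm{gr}_dA$ is normal and finitely generated. All fibers of $f$ on $\mathrm{Proj}\,R$ are irreducible. The ruling defines an affine morphism from $\mathrm{Proj}\,R$ to a curve.*

**Proof.** For a horizontal $v$ at infinity, let $L(v)\ge0$ be its coefficient in the pullback of the divisor $W\subset S$. For any other $v$ over the $f$-line, put $L(v)=L(v^+)$, where $v^+$ is the largest disc of level $0$ containing $v$. The disc $v^+$ is horizontal. Put $L=\sum L(D_i)D_i$. Since $(S,W)$ is purely log terminal, and since $a$ decreases when a disc grows, we have
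$$v(P)\le d(P)L(v)\quad(P\in A),\qquad a(D_i)>a(W)L(D_i)\quad(D_i\ne W). \tag{5.1}$$

We compute $L$ on the curves over a point $c$. Let $D_c$ be the part of $D$ over $c$, and let $\Sigma$ be a component of $W\cap D_c$ which is transversal to the ruling. Take a curve germ $\gamma$ transversal to the center of $d$ in the completion of $\mathbb C^2_{x,y}$, at a general point.

Normalize $\gamma\times\mathbb C_f$ in the function field of $\gamma\times\mathbb C_z$. The boundary curves of the resulting surface are disjoint affine lines, one for each maximal disc of level $0$. Take the germ of this surface at a point given by $\Sigma$. Its transform $Z$ is a divisor in a neighborhood of $D_c$ in $V$. In nearby fibers it meets $D$ only along $W$. It meets no component of $W\cap D_c$ other than $\Sigma$.

By Proposition 2.1, $H^3_c(F_c,\mathbb Q)=0$. So the class of $Z$ in $H^2(D_c,\mathbb Q)$ extends to a neighborhood of the whole fiber of $V$ over $c$. The intersection form on $H^2_c(F)$ is nondegenerate. We can therefore arrange that the restriction of the extended class to a nearby fiber is orthogonal to $H^2_c(F)$. For $c\ne0$ we add a class from $H^2_c(F_c)$; for $c=0$ this holds automatically, since $T$ has no invariants there. The restriction is then a positive multiple of the pullback of $W$.

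It follows that, up to a positive factor, the extended class is that of a divisor $L'$ supported on $D$ and having the same horizontal part as $L$. Restrict $L'$ to the surface constructed as above from another germ $\gamma'$, disjoint from $\gamma$. There $L'$ is numerically trivial on the exceptional curves over $c$. By negative definiteness it is locally proportional to the fiber over the center of $\gamma'$. This means that $L'(v)=L'(v^+)$, and so $L'=L$.

Since $L$ is effective and $Z$ moves with $\gamma$, the divisor $L$ is nef over the $f$-line. Moreover, $\Sigma$ is the only component of $W\cap D_c$ on which it has positive degree.

Let $k\ge0$. Since $a(W)<0$, the divisor $M=(k-a(W))L$ is relatively nef and big. So $H^1(V,K_V+\lceil M\rceil)=0$. By (5.1), we have $K_V+W+\lceil M\rceil\ge\lfloor kL\rfloor$, with equality along $W$, where $K_V=\mathrm{div}\,\Omega$. Hence every section of $\lfloor kL\rfloor|_W$ is the leading form of a polynomial. The converse also follows from (5.1). Thus
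$$R=\bigoplus_{k\ge0}H^0(W,\lfloor kL\rfloor|_W).$$
So $\mathrm{Proj}\,R$ is obtained from $W$ by contracting, in each fiber of $f$, all components except $\Sigma$. These components lie in fibers of the ruling, and all the assertions follow. $\square$

Let $\hat F_c$ and $\hat\Gamma$ be the prime divisors of $\mathrm{Spec}\,R$ given by $f=c$ and by $\Gamma$. On $\mathrm{Spec}\,R$ we have the grading action of $\mathbb C^*$ and the $\mathbb C_+$-action generated by $\hat\partial$. The orbits of the latter project to the lines of the ruling.

**Proposition 5.5.** *Let $c\ne0$, and suppose that $F_c$ is not regular. Then $r=2$, the divisor $\hat\Gamma$ is not $\mathbb C_+$-invariant, and $\mathrm{div}(f-c)=2\hat F_c$.*

**Proof.** Let $\mathrm{div}(f-c)=k\hat F_c$, and let $R'$ be the normalization of $R[\sigma]$, where $\sigma^k=f-c$. This cover is étale in codimension one, so the $\mathbb C_+$-action lifts to it [Va]. The preimage $\Gamma'\subset\mathrm{Proj}\,R'$ of $\Gamma$ is birational to the curve $s^r=\sigma^k+c$.

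The stabilizer in $\mathbb C^*$ of a general $\mathbb C_+$-orbit is finite. If it is nontrivial, it has exactly one fixed point on the orbit. Hence we have:

(∗) At most one non-invariant prime divisor has a nontrivial generic stabilizer in $\mathbb C^*$, and such a divisor meets a general orbit exactly once.

The generic stabilizer of $\hat\Gamma$ is $\mu_m$, and $\hat F_c$ is not invariant.

Suppose that $\hat\Gamma$ is invariant. Then $\Gamma'$ is a component of a fiber of an affine $\mathbb A^1$-fibration on a normal surface. So $\Gamma'\simeq\mathbb C$ [Mi2, Chapter 3], which forces $k=1$. The curve $\Gamma$ has $r\ge2$ distinct points over $c$. Therefore the fiber over $c$ is not a section of the ruling, and by (∗) the generic stabilizer of $\hat F_c$ is trivial.

Suppose that $\hat\Gamma$ is not invariant. By (∗), the generic stabilizer of $\hat F_c$ is again trivial, and $\Gamma'$ is a section of the ruling over an open subset of its base. So $\Gamma'$ is smooth. It is also rational, because $\mathrm{Proj}\,R'$ is a rational surface. Hence $k=1$ or $k=r=2$.

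If $k=1$, then in both cases $\mathrm{Proj}\,R$ is a $\mathbb P^1$-bundle near $c$, and $\Gamma$ meets the fiber in $r$ distinct points. So $R/(f-c)$ is a cone of the generic type, and $F_c$ is regular by Proposition 2.1(1). $\square$

### 5.4. The remaining case

By Propositions 5.2 and 5.5, there is a point $c\ne0$ with $k=r=2$. We keep the notation $R'$, $\sigma$, $\Gamma'$, and we denote by $\iota$ the covering involution.

On a general orbit $\sigma$ is a nonconstant polynomial. So $\sigma^2+c-c'$ is not a proper power there for $c'\ne c$. Hence all fibers of $\sigma$ on $\mathrm{Spec}\,R'$ are reduced, and by (∗) their generic stabilizers are trivial. Since $\Gamma'$ is smooth, we obtain
$$R'=\mathbb C[\sigma,u_1,u_2,\zeta]/(\zeta^m-Q), \tag{5.2}$$
where $Q$ is a binary quadratic form over $\mathbb C[\sigma]$ with discriminant $\sigma^2+c$.

The involution $\iota$ fixes the two points of $\Gamma'$ over $\sigma=0$. It acts nontrivially on the projective line over $\sigma=0$, since the cover is unramified along $\hat F_c$ and this divisor has trivial generic stabilizer. All fibers $F_{c'}$ with $c'\ne0,c$ are regular.

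**Lemma 5.1.** *We have $m=3$, and the periods of $\omega$ on the roots of $H_2(F)$ are nonzero constant multiples of $f^{-5/6}$.*

**Proof.** Complete $F_c$ by means of the filtration induced by $d$, and normalize. Let $H=\sum e_j\Sigma_j$ be the ample divisor at infinity. Let $d_j$ be the degree of $\Sigma_j$ over the reduced fiber of $\mathrm{Proj}\,R$. Then
$$\sum e_jd_j=2,\qquad H\cdot\Sigma_j=\frac{d_j}{2m}.$$

Each $\Sigma_j$ is a sheet of the disc $d$ with respect to $f-c$, and it corresponds to a double root of the leading form. Since $a(d)=-2$, formula (3.1) for $F_c$ gives
$$\mathrm{div}\,\omega+\sum\Sigma_j+C=\alpha H,\qquad\alpha<-2,$$
where $C\ge0$ is the conductor.

Since $m$ is odd, the Cartier index of $H$ is divisible by $m$ at every point of $\Sigma_j$ over one of the two points of $\Gamma$. Recall that the different of the boundary has coefficient $1-1/i$ at a purely log terminal point of index $i$, and coefficient at least $1$ at any other point.

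If there are two components $\Sigma_j$, they meet, and adjunction gives $\alpha/2m\ge-1/m$. If $d_1=2$, it gives $\alpha/m\ge-2/m$. Both inequalities are false.

So $H=2\Sigma$, $\Sigma^2=1/4m$, and $2\alpha$ is an integer at most $-5$. Adjunction now leaves exactly two singular points on $\Sigma$. They are purely log terminal, of indices $m$ and $lm$ for some $l$, and
$$-\frac5{4m}\ge\frac{2\alpha}{4m}\ge-\frac1m-\frac1{lm}+C\cdot\Sigma.$$
Since $lm\,\Sigma^2$ is an integer, $4$ divides $l$. Hence $l=4$, $2\alpha=-5$ and $C=0$.

Thus $F_c$ is normal. We have $H^1(\mathcal O(-\Sigma))=0$, and $H^1(\Sigma,\lfloor k\Sigma|_\Sigma\rfloor)=0$ for $k\ge0$. So the graded ring of $F_c$ with respect to $\Sigma$ is the full section ring of $\Sigma|_\Sigma$. This is the Gorenstein toric cone $\xi\eta=\zeta_1^m$, with weights $(m,4m,5)$.

On the other hand, $R_2/(f-c)\ne0$. So $F_c$ carries a nonconstant function with a pole of order at most $4$ along $\Sigma$. Therefore $m=3$, and $F_c$ has an equation $\xi\eta=P(\zeta_1)$ with $P$ cubic. It is smooth by Proposition 2.1(1). Thus the periods of the roots do not vanish at $c$. As they do not vanish at the regular fibers either, they are monomials in $f$.

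To find the exponent, we use (5.2). Near $f=0$ the threefold $X$ has an equation
$$u_2^2+fu_1^2+(p_1\zeta+p_0)u_1=P(\zeta),$$
where $P$ is a monic cubic and all coefficients are power series in $f$. The fiber $f=0$ is a plane only if $p_1(0)=0\ne p_0(0)$. After we complete the square, the roots of the cubic become distinct multiples of $f^{-1/3}$, to leading order. The periods are their differences, multiplied by a unit and by $f^{-1/2}$. $\square$

**The proof of Lemma II.** Over the field of Puiseux series in $1/f$, write $X_K$ as $\xi\eta=P(\zeta)$. Here $P$ is a monic cubic without quadratic term, and the $d$-leading forms of $\xi,\eta$ are factors of $Q$. We normalize degrees by $v(\sigma)=1$, so that $v(f)=2$.

The form $\hat\Omega$ generates the canonical module of $R'$. Hence, up to a constant,
$$\omega=\frac{d\xi\wedge d\zeta}{\xi\,\sigma\sqrt{\sigma^2+c}}.$$
By Lemma 5.1, the differences of the roots of $P$ have degree $2-5/3=1/3$. So the weights $v(\zeta)=1/3$ and $v(\xi)=v(\eta)=1/2$ define a degree function $v$. The Galois group interchanges $\xi$ and $\eta$ up to scalars. After replacing $(\xi,\eta)$ by a suitable pair $(\lambda\xi,\lambda^{-1}\eta)$, we may assume that $v$ is Galois invariant.

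We compute the graded ring of $R'$ with respect to $v$. Choose the $\mathbb C[\sigma]$-basis $u_1,u_2$ of $R'_3$ to be $v$-orthogonal. The discriminant of $Q$ has degree two, so $v(u_1)=-e$ and $v(u_2)=e$ for some $e\ge0$.

Suppose that $e>0$. Then the coefficient of $u_2^2$ in $Q$ has degree less than $1$. It is nonzero, since $\Gamma'$ is irreducible. Completing the square, we get $Q=u_2^2-(\sigma^2+c)u_1^2$, where $u_1,u_2$ are eigenvectors of $\iota$. Their ratio equals $\sqrt f$ on $\Gamma'$ and is therefore $\iota$-invariant. Then $\iota$ acts trivially on the projective line over $\sigma=0$, a contradiction.

Hence $e=0$, and
$$\mathrm{gr}_vR'=\mathbb C[\sigma,l_1,l_2,\zeta]/(\zeta^3-\sigma l_1l_2),\qquad v(l_1)=v(l_2)=0.$$
Here $\iota$ interchanges the linear forms $l_1,l_2$, up to scalars.

Take $u_1,u_2$ to be eigenvectors of $\iota$. The invariant monomials $\sigma^i\zeta^ju_1^ku_2^l$ with $i\le1$ and $j\le2$ form a $v$-orthogonal $\mathbb C[f]$-basis of $R$. Their degrees lie in $[0,2)$. Each of them lifts to an element of $A$ of the same $v$-degree, by induction on $d$. Indeed, there is such a lift over $\mathbb C((1/f))$. It differs from a lift in $A$ by a combination of earlier basis elements, and the negative powers of $f$ in this combination contribute only terms of negative degree. Consequently,
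$$\mathrm{gr}_d\,\mathrm{gr}_vA=\mathrm{gr}_vR.$$

Some coordinate of $X$ has positive $v$-degree. Take a partial derivative which kills it, and pass to leading parts twice. We get a nonzero bihomogeneous locally nilpotent derivation $\partial$ of $\mathrm{gr}_vR$ whose kernel contains an element of positive $v$-degree. The substitution
$$\sigma=w_0^3,\qquad l_1=w_1^3,\qquad l_2=w_2^3,\qquad\zeta=w_0w_1w_2$$
defines a Galois cover of $\mathrm{Spec}\,\mathrm{gr}_vR$ which is étale in codimension one. So $\partial$ lifts to $\mathbb C[w_0,w_1,w_2]$ and commutes with the covering group.

Suppose that $\partial w_0\ne0$. Then $w_0$ does not divide $\partial w_0$, so $\partial$ has $v$-degree $-1/3$. Hence its kernel is $\mathbb C[w_1,w_2]$, which contains no element of positive $v$-degree.

Suppose that $\partial w_0=0$. Then the kernel is generated by $w_0$ and one linear form in $w_1,w_2$. This is impossible too, since the covering group acts irreducibly on the span of $w_1$ and $w_2$.

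Both possibilities lead to a contradiction. Lemma II is proved, and with it the Main Theorem. $\square$
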